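\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gd}{Gd}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
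\numberwithin{equation}{section}

\title{Orbifold cohomology is a direct summand of every resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The McKay correspondence identifies the Chen--Ruan cohomology of an orbifold with the cohomology of a crepant resolution, when one exists. We prove that, for an orbifold with canonical singularities, the twisted sectors occur as direct summands in the decomposition theorem for \emph{every} projective resolution, in the degrees prescribed by their ages. Fractional ages obey a semicontinuity law of Varchenko--Steenbrink type. If the canonical class of the orbifold is nef, the resulting inequalities of Betti numbers hold for every smooth projective birational model. The proof combines a complex of chains on arc spaces with the hard Lefschetz theorem.

\medskip\noindent
2020 Mathematics Subject Classification: 14E16, 14E18, 14E30, 55N32.

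\noindent
Keywords and Phrases: Orbifold cohomology, McKay correspondence, minimal models, arc spaces, decomposition theorem.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chen and Ruan \cite{CR} attach to an orbifold $\cY$ a rationally graded cohomology ring, whose underlying vector space is
\[
H^*_{\orb}(\cY)=\bigoplus_g H^{*-2a_g}(Y_g).
\]
Here $Y_g$ runs over the \emph{sectors}, that is, the coarse spaces of the components of the inertia stack, and $a_g\in\Q$ is the age. Ruan's conjectures \cite{Ruan} compare this ring with the cohomology of a crepant resolution of the coarse space $Y$. Their hyper-K\"ahler form was refined to motives by Fu--Tian--Vial \cite{FTV}, and to higher Chow groups and higher K-theory by Fu--Nguyen \cite{FN}. The additive statement underlying all these conjectures is the cohomological McKay correspondence.

\begin{theorem}[Batyrev \cite{Bat}, Denef--Loeser \cite{DL2}, Lupercio--Poddar \cite{LP}, Yasuda \cite{Ya}]\label{thm:known}
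\leavevmode
\begin{enumerate}[$(i)$]
\item If $G\subset \mathrm{SL}_n(\C)$ is finite and $X\to\C^n/G$ is a crepant resolution, then $b_{2k}(X)$ is the number of conjugacy classes of age $k$.
\item If $\cY$ is a projective orbifold and $X$ is a smooth projective variety K-equivalent to $Y$, then $H^*(X)\simeq H^*_{\orb}(\cY)$ as graded vector spaces.
\end{enumerate}
\end{theorem}

For most orbifolds these statements are empty. For instance, a singular terminal quotient has no crepant resolution. We show that one half of the correspondence holds without crepancy.

\subsection{Arbitrary resolutions}

We call $\cY$ \emph{canonical} if $Y$ has canonical singularities. By the Reid--Tai criterion, this means that $a_g\ge1$ for all twisted sectors. Gorenstein orbifolds, and in particular symplectic ones, are canonical. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\cY$ be a canonical orbifold and $X$ a smooth variety. Assume that $X$ and $Y$ are projective over a variety $S$ and birational over $S$, and that $K_Y$ is nef over $S$. Denote by $f\colon X\to S$ and $f_g\colon Y_g\to S$ the structure maps. Then, for every $\theta\in[0,1)$, the complex
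\[
\bigoplus_g Rf_{g*}\Q_{Y_g}\bigl[-2\lfloor a_g+\theta\rfloor\bigr]
\]
is isomorphic to a direct summand of $Rf_*\Q_X$.
\end{theorem}

For $S=Y$ the nefness assumption is automatic, so the theorem applies to every projective resolution of $Y$. If $\cY$ is Gorenstein, the ages are integers and $\theta$ plays no role. In general each $\theta$ gives a different constraint. The local form of the theorem extends Theorem \ref{thm:known} $(i)$.

\begin{corollary}\label{cor:local}
Let $G\subset\mathrm{GL}_n(\C)$ be a finite group whose non-trivial elements have age at least $1$, and let $X\to\C^n/G$ be any projective resolution. For every integer $k$ and every half-open interval $J$ of length one containing $k$,
\[
\#\{\text{conjugacy classes }[g]\text{ with }\age(g)\in J\}\ \le\ b_{2k}(X).
\]
The same inequality holds with $X$ replaced by its fibre over the origin.
\end{corollary}

These inequalities have the shape of the semicontinuity theorem of Varchenko \cite{Va} and Steenbrink \cite{St}, with the ages in the role of the spectrum of a singularity.

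\subsection{Minimal models}

Wang \cite{Wa} proposed that a birational class should carry a minimal cohomology, realized by its minimal models. He proved that smooth minimal models minimize $H^2$, as well as the number of points over finite fields. When $S$ is a point, Theorem \ref{thm:main} gives minimality in all degrees, and shows that for orbifolds the minimal cohomology is that of Chen--Ruan.

\begin{corollary}\label{cor:global}
Let $\cY$ be a canonical projective orbifold and $X$ a smooth projective variety birational to $Y$. Assume either that $X\dashrightarrow Y$ is a morphism, or that $K_Y$ is nef.
\begin{enumerate}[$(i)$]
\item For all $k\in\Z$ and $\theta\in[0,1)$, we have $\sum_g b_{k-2\lfloor a_g+\theta\rfloor}(Y_g)\le b_k(X)$. In particular, if $\cY$ is Gorenstein, then $\dim H^k_{\orb}(\cY)\le b_k(X)$.
\item We have $\dim H^*_{\orb}(\cY)=\dim H^*(X)$ if and only if $X$ and $Y$ are K-equivalent.
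\end{enumerate}
\end{corollary}

Thus the orbifold side of the hyper-K\"ahler resolution conjecture bounds from below the cohomology of all smooth models of a symplectic orbifold, whether or not a hyper-K\"ahler resolution exists. Our results concern rational constructible complexes. We do not prove their analogues for Chow motives or for the higher invariants of \cite{FN}.

\subsection{The method and earlier work}

Motivic integration expresses the difference of the two Poincar\'e polynomials as a volume, and this controls the sign of its leading coefficient only. Kawamata's DK hypothesis \cite{Ka} predicts an embedding of derived categories, and the blow-up formula of Iritani \cite{Ir}, used in \cite{KKPY}, decomposes quantum cohomology. Neither retains the cohomological degree.

We construct one complex, built from chains on arc spaces, with two completions. They compute $Rf_*\Q_X$ and the sum of the sectors (\S\ref{sect:complex}--\S\ref{sect:novikov}). This gives a surjection which never lowers degrees and which is compatible with a deformation of the Lefschetz operator of $X$. The hard Lefschetz theorem turns it into an inequality in each degree (\S\ref{sect:application}).

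The schemes of arcs with moving zeros that we use come from Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr1}, see also Ng\^o \cite{Ngo}. Their factorization is in the sense of Beilinson--Drinfeld \cite{BD}, and twisted arcs are those of \cite{DL2,Ya}. The idea of comparing birational models through two Novikov completions of one complex is McLean's \cite{McL}, in Floer theory. Other cohomological refinements of motivic integration were given by Drinfeld \cite{Dr2}, Huang--Satriano--Usatine \cite{HSU} and Budur \cite{Bu}.

\subsection{Notation and Convention}

We work over $\C$, and varieties are irreducible. Sheaves and cohomology are taken in the classical topology, with rational coefficients. An \emph{orbifold} is a connected smooth separated Deligne--Mumford stack of finite type, whose stabilizers are trivial in codimension one. We put $n=\dim X$ and $n_g=\dim Y_g$. Inversion identifies $Y_g$ with $Y_{g^{-1}}$ over $Y$, and $a_g+a_{g^{-1}}=n-n_g$.

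\section{Preliminaries on chains and arcs}

\subsection{Semi-algebraic chains}\label{subsect:chains}

Let $Z$ be a separated scheme of finite type. Its group of \emph{$d$-chains} is $\varinjlim H_d^{BM}(Z'\setminus Z'')$, where $Z''\subset Z'$ run over the closed semi-algebraic subsets of $Z(\C)$ with $\dim Z'\le d$ and $\dim Z''<d$. We use the following standard facts (\emph{cf.} \cite[\S9.2]{KS}).
\begin{enumerate}[(C1)]
\item Chains compute Borel--Moore homology. Given $p\colon Z\to S$, the chains over the semi-algebraic open subsets of $S$ define a complex of sheaves representing $Rp_*\omega_Z$, where $\omega_Z$ is the dualizing complex.
\item A finite partition of $Z$ into locally closed subschemes decomposes each chain uniquely into \emph{components}. Here a chain on a piece is identified with its closure.
\item Products, smooth pull-backs and proper push-forwards are compatible with the boundary. An algebraic cycle has zero boundary.
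\end{enumerate}

\subsection{Cylinders}

A \emph{cylinder} is the limit $Z$ of a tower $\cdots\to Z_2\to Z_1$ of separated schemes of finite type, whose transition maps are Zariski locally trivial bundles of affine spaces. Its chains are the direct limit, under pull-back, of the chains of the $Z_r$. Their dimension is well defined modulo $2$; we call it their \emph{parity}.

We call a morphism of cylinders $Z'\to Z$ \emph{smooth} if each composite $Z'\to Z_r$ is formally smooth. Such a composite factors through some $Z'_{r'}$. The map $Z'_{r'}\to Z_r$ is then smooth, because $Z'\to Z'_{r'}$ has local sections. Hence chains can be pulled back along smooth morphisms. In particular, they do not depend on the tower.

A separated scheme of finite presentation over a cylinder comes by base change from a finite level, so it is again a cylinder. Thus (C2) and (C3) extend to finitely presented subschemes and proper morphisms.

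\subsection{Change of variables}\label{subsect:change}

Let $Z$ be smooth of relative dimension $\nu$ over $\C[t]$. Its sections over $\C[[t]]$ form a cylinder $JZ=\varprojlim J_rZ$. A variety is regarded as a constant family over $\C[t]$.

Let $x\colon Z\to\A^\nu$ have Jacobian of finite order $j$ along an arc $\gamma$. For $r\gg j$, Hensel's lemma shows that $x$ maps the set $\gamma+t^r(dx)^{-1}\C[[t]]^\nu$, written in local coordinates, bijectively onto $x(\gamma)+t^r\C[[t]]^\nu$. These sets have complex codimensions $r\nu-j$ and $r\nu$. Therefore a chain of real codimension $c$, along which the Jacobian has order $j$, has an image of real codimension $c+2j$ (\emph{cf.} \cite[Lemma 3.4]{DL1}).

\subsection{The decomposition theorem}\label{subsect:BBD}

Let $p\colon Z\to S$ be projective, with $Z$ a rational homology manifold of dimension $d$, for instance $X$ or $Y_g$. By \cite{BBD,Sa}, the complex $Rp_*\Q$ is the direct sum of its shifted perverse cohomology sheaves ${}^pH^k$, and these are semisimple. Moreover, a relatively ample class $\lambda$ induces isomorphisms $\lambda^k\colon{}^pH^{d-k}\to{}^pH^{d+k}$.

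Theorem \ref{thm:main} is therefore an inequality between multiplicities of simple perverse sheaves. Each multiplicity can be computed on any Zariski open set meeting the support. \emph{From now on we keep the hypotheses of Theorem \ref{thm:main} and assume that $S$ is affine.}

\section{The complex of factorizable chains}\label{sect:complex}

\subsection{Set-up}\label{subsect:setup}

Let $\phi\colon X\dashrightarrow Y$ be the birational map. As $Y$ is canonical, $K_X\ge\phi^*K_Y$. As $K_Y$ is nef, the negativity lemma gives the same inequality between the pull-backs to a common resolution. Since $X$ is smooth, it follows that $\phi^{-1}$ contracts no divisor (see \cite[1.4 and 1.11]{Wa}). So $X$ and $Y$ have a common open subset $Y^\circ$ whose complement in $Y$ has codimension at least two.

Fix $m>0$ such that $m$ times any Weil divisor on $Y$ is Cartier. Let $H$ be an ample divisor on $X$ divisible by $m$. Let $H'$ be the pull-back by $\phi$ of an ample Cartier divisor on $Y$, plus the sum of the divisors contracted by $\phi$. Let $M$ be the free abelian group on four symbols $O,H,H',mK$, standing for the divisors $0,H,H',mK_X$. Put $N=\Hom(M,\Z)$ and $T=\Spec\C[M]$. The $T$-torsors
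\[
P_X=\Spec_X\bigoplus_{D\in M}\mathcal O_X(D),\qquad P_Y=\Spec_Y\bigoplus_{D\in M}\mathcal O_Y(\phi_*D)
\]
agree over $Y^\circ$, and $\mathcal O(P_X)\subset\mathcal O(P_Y)$. There is a nowhere vanishing $m$-canonical form $\Omega$ on $P_X$, of weight $-mK$. It also vanishes nowhere on the smooth stack $P_Y\times_Y\cY$.

Let $M_X\subset M$ consist of the globally generated divisors. Let $M_Y$ consist of those $D$ for which $\phi_*D$ is globally generated and $D\ge\phi^*\phi_*D$; for such $D$ we have $H^0(X,D)=H^0(Y,\phi_*D)$. Let $\Sigma_X,\Sigma_Y\subset N$ be the monoids of elements which are non-negative on $M_X$, \emph{resp.} $M_Y$. For every rational $\epsilon>0$, a multiple of $K+\epsilon H'$ lies in $M_Y$. Hence
\begin{equation}\label{eq:nef}
K\cdot\beta\ge0\qquad\text{for all }\beta\in\Sigma_Y .
\end{equation}

For $c\gg0$, consider the two bases of $M$
\[
\cD_X=O+cH+\{0,H,H',mK\}\subset M_X,\qquad \cD_Y=O+cH'+\{0,H,H',mK\}\subset M_Y.
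\]
Their elements are very ample on $X$, \emph{resp.} on $Y$. Let $P$ be the spectrum of the subalgebra of $\mathcal O(P_X)$ generated over $\mathcal O(S)$ by the $H^0(X,D)$ with $D\in\cD_X\cup\cD_Y$. It is an affine $T$-variety over $S$.

Both $P_X$ and $P_Y$ are open in $P$. Indeed, after inverting one section of each $D\in\cD_X$, the ring $\mathcal O(P)$ becomes the full ring of functions on the corresponding affine open subset of $P_X$. The same holds for $Y$.

Put $\nu=\dim P$, and choose algebraically independent homogeneous functions $x=(x_1,\dots,x_\nu)$ on $P$. Choose a non-zero homogeneous function $\delta$ such that $U=\{\delta\ne0\}$ is contained in the torsor over $Y^\circ$ and $x\colon U\to\A^\nu$ is \'etale.

\subsection{Arcs with moving zeros}

Let $Z$ be an affine scheme of finite type over $\C[t]$, with a morphism $Z\to P\times\A^1$ which is \'etale where $t\delta\neq0$. The main example is $Z=P\times\A^1$, for which we omit $Z$ from the notation.

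\begin{definition}
For a $\C$-algebra $R$ and a monic $q\in R[t]$, let $R_q$ be the $w$-adic completion of $R[t]$, where $w=tq$. For $e\ge0$ put
\[
\cN_e(Z)(R)=\{(q,\gamma)\ :\ \deg q=e,\ \gamma\in Z(R_q),\ \delta(\gamma)\in qR_q^\times\}.
\]
Define $\cN'_e(Z)$ in the same way, but with $q(0)\in R^\times$ and $w=q$. For $Z^\circ\subset Z$ open, $\cN_e(Z^\circ)$ and $\cN_e'(Z^\circ)$ are the open subfunctors on which $\gamma$ lands in $Z^\circ$.
\end{definition}

A complex point of $\cN_e$ consists of an arc at $t=0$ and an arc at each non-zero root of $q$. Expansion in powers of $w$ shows that $w$ is not a zero divisor in $R_q$, and that the pairs $(q,x)$ with $x\in R_q^\nu$ form an affine space $\A^\infty$.

\begin{lemma}[\emph{cf.} \cite{Dr1}]\label{lem:fp}
The maps $(q,\gamma)\mapsto(q,x(\gamma))$ from $\cN_e(Z)$ and $\cN'_e(Z)$ to $\A^\infty$ are representable, separated, unramified and of finite presentation. In particular, these functors are cylinders.
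\end{lemma}

\begin{proof}
Being \'etale over $\C[t,x]$, the algebra $\mathcal O(Z)[1/t\delta]$ is presented by a square system $\Theta(t,x,y)=0$ with $\partial\Theta/\partial y$ invertible modulo $\Theta$. Since $t\delta(\gamma)$ generates $(w)$, a point over $(q,x)$ is a solution $y$ with entries in $w^{-h}R_q$, for a fixed $h$. It is subject to the conditions that the generators of $\mathcal O(Z)$ take values in $R_q$ and that $\delta(\gamma)/q$ is a unit of $R_q$. These are finitely many closed or open conditions on the coefficients.

There is an $h'$, depending only on $\Theta$ and $h$, with the following property for $\ell\gg0$. If $y$ has entries in $w^{-h}R_q$ and $\Theta(t,x,y)\equiv0\bmod w^\ell$, then there is a unique exact solution congruent to $y$ modulo $w^{\ell-h'}$. This is Newton's method. Truncation at a sufficiently high order therefore exhibits the functor of exact solutions as a retract of the affine finitely presented scheme of truncated approximate solutions. So it is affine and finitely presented over $\A^\infty$. Finally, infinitesimal liftings of a solution are unique in $R_q[1/w]$.
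\end{proof}

\begin{lemma}\label{lem:smooth}
Let $Z^\circ\subset Z$ be open and smooth over $\C[t]$. Then $\cN_e'(Z^\circ)$ is smooth, and expansion at $t=0$ is a smooth morphism $\cN_e(Z^\circ)\to JZ^\circ$.
\end{lemma}

\begin{proof}
Let $\mathfrak n\subset R$ be an ideal of square zero. Take a point $(q,\gamma)$ of $\cN_e(Z^\circ)$ over $R/\mathfrak n$ and a lifting of its $r$-jet to $R$. The ring $R_{\tilde q}$ does not depend on the monic lifting $\tilde q$ of $q$. The data define a point of $Z^\circ$ over a quotient of $R_{\tilde q}$ by an ideal of square zero, which lifts to $\tilde\gamma\in Z^\circ(R_{\tilde q})$. By Weierstrass division, $\delta(\tilde\gamma)$ is a unit times a unique monic lifting of $q$. The same argument without the jet applies to $\cN'_e$.
\end{proof}

When $q$ and $q'$ are coprime, the Chinese remainder theorem gives the \emph{factorization map}
\[
\mu\colon(\cN_e\times\cN'_{e'})_{\mathrm{coprime}}\longrightarrow\cN_{e+e'},
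\]
and similarly for $\cN'_e\times\cN'_{e'}$. It is \'etale, being a base change of $(q,q')\mapsto qq'$. Let $A_e\subset\cN_e$ be the fibre over $q=t^e$, that is, the space of arcs in $P$ with $\ord\delta=e$. Through $\mu$, the order of $q$ at $0$ gives a partition
\begin{equation}\label{eq:partition}
\cN_e=\bigsqcup_{c\le e}A_c\times\cN'_{e-c}.
\end{equation}

\subsection{Degrees and the boundary operator}

Let $u=(dx_1\wedge\dots\wedge dx_\nu)^{\otimes m}/\Omega\in\mathcal O(U)^\times$. For a complex point $(q,\gamma)$, let $j$ be $1/m$ times the sum of the orders of $u(\gamma)$ at the roots of $w$. The function $j$ is locally constant on $\cN_e$ and $\cN'_e$. Indeed, $u^{\pm1}\delta^k$ are regular on $P$ for large $k$, and their total orders are upper semicontinuous with constant sum $2ke$.

\begin{definition}
A chain on $\cN_e$ or $\cN_e'$, whose image in $\A^\infty$ has real codimension $c$, has \emph{degree} $c-2e-2j$.
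\end{definition}

Degrees are rational numbers. They add under $\mu$, and the boundary raises them by one. By \S\ref{subsect:change}, the degree of a chain on $A_e\cap JP_X$ is its real codimension in $JP_X$. All our complexes are graded by degree and by parity, and signs are governed by parity. Such a complex is a direct sum of ordinary complexes.

Let $\Gamma_e$ be the closure in $\cN'_e$ of the fundamental cycle of $\cN'_e(P_X)$.

\begin{lemma}\label{lem:Gamma}
The algebraic cycles $\Gamma_e$ have degree $0$, and $\mu^*\Gamma_{e+e'}=\Gamma_e\times\Gamma_{e'}$.
\end{lemma}

\begin{proof}
The second assertion holds because \'etale pull-back commutes with closure. For the first, represent a point of a finite level of $\cN_e'(P_X)$ by convergent arcs, and translate them by small general vectors in local coordinates. By Rouch\'e's and Sard's theorems, we obtain nearby points whose arcs meet the reduced divisor $\{\delta=0\}$ transversally, outside any given subset of codimension two. So such points are dense.

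Transversal arcs have complex codimension one in $JP_X$. A family of such points with $r$ distinct roots therefore has an image of complex codimension $(e-r)+(r+j)$ in $\A^\infty$.
\end{proof}

\begin{definition}
A \emph{factorizable chain} is a sequence $(\eta_e)_{e\ge0}$ of chains on the $\cN_e$ such that $\mu^*\eta_{e+e'}=\eta_e\times\Gamma_{e'}$ for all $e,e'$.
\end{definition}

As $\partial\Gamma_e=0$, factorizable chains form a complex. Let $\alpha_e$ be the component of $\eta_e$ on $A_e$. By \eqref{eq:partition} we have
\[
\eta_e=\sum_{c\le e}\alpha_c\times\Gamma_{e-c}.
\]
Conversely, Lemma \ref{lem:Gamma} shows that this formula defines a factorizable chain for any sequence $(\alpha_e)$. We obtain on such sequences an odd differential $\partial$ of degree one. Its component from $A_c$ to $A_e$ sends $\alpha$ to the part of the boundary of the closure of $\alpha\times\Gamma_{e-c}$ which lies on $A_e$. For $c=e$ this is the usual boundary.

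\subsection{Strata and shifts}

Let $\gamma\in U(\C((t)))$ lie over an arc of $S$. By properness, there are unique $\beta_X,\beta_Y\in N$ such that $t^{-\beta_X}\gamma\in JP_X$ and $t^{-\beta_Y}\gamma\in JP_Y$. They satisfy
\begin{equation}\label{eq:order}
\min_{s\in H^0(X,D)}\ord s(\gamma)=
\begin{cases}D\cdot\beta_X&\text{if }D\in M_X,\\ D\cdot\beta_Y&\text{if }D\in M_Y.\end{cases}
\end{equation}
The left-hand side is always at least $D\cdot\beta_X$, so that
\begin{equation}\label{eq:difference}
\beta_Y-\beta_X\in\Sigma_Y.
\end{equation}

Let $I$ be the set of triples $i=(\ord\delta(\gamma),\beta_X,\beta_Y)$ which occur, and let $A_i$ be the corresponding set of loops $\gamma$. We write $i\le i'$ if $i'-i\in\Z_{\ge0}\times\Sigma_X\times\Sigma_Y$. Intervals in this poset are finite. The group $N$ acts freely on $I$, by $\gamma\mapsto t^\beta\gamma$.

By \eqref{eq:order}, the set $A_i$ consists of arcs in $P$ exactly when $\beta_X$ is non-negative on $\cD_X$ and $\beta_Y$ on $\cD_Y$. This condition is preserved when $i$ increases. It can be achieved by a shift, because all elements of $\cD_X\cup\cD_Y$ have coefficient $1$ on $O$. Each $A_e$ is a finite union of such locally closed strata, since for $D\in\cD_X\cup\cD_Y$ a power of $\delta$ lies in the ideal generated by $H^0(X,D)$.

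Let $\cC_i$ be the sheaf on $S$ of $T$-invariant chains on $A_i$, taken with respect to $\gamma\mapsto\gamma(0)$.

\begin{proposition}\label{prop:complex}
The differential $\partial$ defines odd maps $\partial_{i'i}\colon\cC_i\to\cC_{i'}$ of degree one, for all $i,i'\in I$, with the following properties.
\begin{enumerate}[$(i)$]
\item $\partial_{i'i}=0$ unless $i\le i'$, the map $\partial_{ii}$ is the usual boundary, and $\sum_{i'}\partial_{i''i'}\partial_{i'i}=0$.
\item The shift by $\beta\in N$ induces an even isomorphism $Q^\beta$ of degree $-2K\cdot\beta$, commuting with $\partial$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider first the strata consisting of arcs in $P$. Let $D\in M_X\cup M_Y$, and let $k$ be the value of \eqref{eq:order} on $A_i\subset A_c$. The conditions $s(\gamma)\in t^kR_q$, for generators $s$ of $H^0(X,D)$, define a closed subscheme of $\cN_e$. It contains $A_i\times\cN'_{e-c}(P_X)$, because the $s$ are regular on $P_X$. So it contains the closure of this set, and \eqref{eq:order} cannot decrease under $\partial$. This gives $(i)$.

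Let $\beta$ be non-negative on $\cD_X\cup\cD_Y$, and let $k$ be its value on the weight of $\delta$. The map $(q,\gamma)\mapsto(t^kq,t^\beta\gamma)$ is a finitely presented closed immersion $\cN_e\to\cN_{e+k}$. Its image is defined by the divisibility of the generators of $\mathcal O(P)$ by suitable powers of $t$. On $\cN'_e$, the shift is an automorphism preserving $\Gamma_e$. Hence $Q^\beta$ commutes with $\partial$.

Let $D$ be the sum of the weights of $x_1,\dots,x_\nu$. The shift increases the complex codimension of the image under $x$ by $D\cdot\beta$, and increases $j$ by $(D+K)\cdot\beta$. So $Q^\beta$ has degree $-2K\cdot\beta$.

These $\beta$ generate $N$. Thus $\partial$ and the degree extend uniquely to all of $I$, compatibly with shifts.
\end{proof}

\begin{remark}\label{rmk:parameter}
Given a $T$-variety $B$ over $S$, the same construction applies to invariant chains on the $A_i\times_SB$. It is compatible with smooth pull-back and proper push-forward in $B$. When $T$ acts trivially on $B$, it yields sheaves on $B$.
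\end{remark}

\section{The smooth model and the orbifold}\label{sect:levels}

The $\cC_i$ with $\beta_X=0$ form a complex $\cC^X$, and those with $\beta_Y=0$ form a complex $\cC^Y$. We identify them with
\[
\cK_X=Rf_*\Q_X\qquad\text{and}\qquad\cK_Y=\bigoplus_gRf_{g*}\Q_{Y_g}[-2a_g].
\]
The formal shift by $2a_g$ changes the degree and does not change the parity.

\subsection{Ordinary arcs}

\begin{proposition}\label{prop:X}
The complex $\cC^X$ is the complex of $T$-invariant chains on $JP_X$, graded by codimension, with the usual boundary. In particular $\cC^X\simeq\cK_X$.
\end{proposition}

\begin{proof}
The codimension of $\{\ord\delta\ge e\}$ in $JP_X$ tends to infinity. So a chain $\alpha$ on $JP_X$ of given codimension is the same as a sequence of chains $\alpha_e$ of that degree on the $A_e\cap JP_X$.

By Lemma \ref{lem:smooth}, we can pull $\alpha$ back to $\cN_e(P_X)$. The result is $\sum\alpha_c\times\Gamma_{e-c}$. Since $\cN_e(P_X)$ is an open neighbourhood of $A_e\cap JP_X$, and pull-back commutes with the boundary, $\partial$ is the usual boundary. Finally, $J_rP_X/T$ is an iterated affine bundle over $X$, and we apply (C1).
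\end{proof}

\subsection{Twisted arcs}

\'Etale locally on $Y$, we can write $\cY=[\tilde Y/G]$ with $\tilde Y$ smooth and affine and $G$ finite of order $l$. Put $\tilde P=P_Y\times_Y\tilde Y$. For $g\in G$, let $Z_g$ be the subscheme of the Weil restriction of $\tilde P$ from $\C[t^{1/l}]$ to $\C[t]$ on which the substitution $t^{1/l}\mapsto e^{2\pi i/l}t^{1/l}$ acts as $g$.

Being the fixed locus of a finite group, $Z_g$ is smooth over $\C[t]$. Its arc space $JZ_g$ is the space of $g$-twisted arcs, a tower of affine bundles over $\tilde P^g$. Over $t\neq0$ the scheme $Z_g$ is a form of $\tilde P$. Hence the natural map $Z_g\to P_Y\times\A^1$ is \'etale over $Y^\circ\times\mathbb G_m$.

\begin{proposition}\label{prop:Y}
Locally on $Y$, the complex $\cC^Y$ is the complex of $(G\times T)$-invariant chains on $\bigsqcup_gJZ_g$, with the usual boundary. The degree is the codimension plus twice the age. In particular $\cC^Y\simeq\cK_Y$.
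\end{proposition}

\begin{proof}
Passing to an \'etale neighbourhood in $Y$ changes $\cN_e(P_Y)$ by an \'etale morphism, so we may assume $P_Y=\tilde P/G$. By Lemma \ref{lem:fp}, the map
\[
\rho\colon\bigsqcup_g\cN_e(Z_g)\longrightarrow\cN_e(P_Y)
\]
is unramified and of finite presentation. At a finite level it is therefore a closed embedding on each analytic germ.

An arc $z\in A_e\cap JP_Y$ has exactly $l$ liftings to $\tilde P(\C[[t^{1/l}]])$. They are permuted simply transitively by $G$, and each is $g$-twisted for a unique $g$. Fix a lifting $\tilde z$. Call a point of $\cN_e(P_Y)$ \emph{good} if its arcs at the non-zero roots of $q$ are centred over $Y^\circ$.

We claim that the image of the germ at $\tilde z$ contains all good points near $z$. By curve selection, it suffices to lift a point $(q,\gamma)$ over $R=\C[[\epsilon]]$, with special point $z$ and good generic point. Here $R_q=R[[t]]$. Pull back $\tilde P\to P_Y$ to the regular surface $\Spec R[[t^{1/l}]]$, and normalize. The resulting $G$-cover is \'etale where $q\ne0$. It is \'etale at the generic points of the non-zero roots of $q$ by goodness, and at the generic point of $t=0$ by Abhyankar's lemma. By purity of the branch locus it is \'etale, hence trivial. Its section through $\tilde z$ is the required lifting.

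In particular, $\rho$ is a topological $G$-covering over $A_e$. As in Proposition \ref{prop:X}, the sequences $(\alpha_e)$ therefore correspond to the $G$-invariant chains $\tilde\alpha$ on $\bigsqcup JZ_g$.

The pull-back of $\tilde\alpha$ to $\cN_e(Z_g)$ is $\sum\tilde\alpha_c\times[\cN'_{e-c}(Z_g)]$. By the transversality argument of Lemma \ref{lem:Gamma}, the points centred over $Y^\circ$ are dense in $\cN'_{e-c}(Z_g)$ and in the part of $\Gamma_{e-c}$ lying in $\cN'_{e-c}(P_Y)$. On these points, the map $\cN'_{e-c}(Z_g)\to\cN'_{e-c}(P_Y)$ is \'etale. By the claim, $\rho$ thus identifies the germ of the pull-back of $\tilde\alpha$ at $\tilde z$ with the germ of $\sum\alpha_c\times\Gamma_{e-c}$ at $z$. Hence the two boundaries agree.

Choose local coordinates $v_k$ on $\tilde P$ on which $g$ acts by $e^{2\pi i\epsilon_k}$, with $0\le\epsilon_k<1$. Then the $t^{-\epsilon_k}v_k$ are coordinates on $Z_g$. So $\Omega$ vanishes to order $m\age(g)$ along $t=0$, and the Jacobian of $x$ on $Z_g$ has order $j+\age(g)$. The formula for the degree follows from \S\ref{subsect:change}.

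Finally, each arc determines a point of a sector, namely the class of $(g,\tilde z(0))$. The fundamental cycles of the $JZ_g$ identify the complex locally with the $G$-invariant part of $\bigoplus_g\Q_{\tilde Y^g}[-2\age(g)]$. This is independent of the chart, and gives the last assertion.
\end{proof}

\subsection{Lifting the two identifications}

Let $\Gd$ denote the Godement resolution, an exact functor with values in complexes of injective sheaves of $\Q$-vector spaces. For a finite set $I_0\subset I$, let $\cC_{\ge I_0}$ be the product of the $\Gd\cC_i$ over all $i$ lying above an element of $I_0$, with the total differential.

\begin{proposition}\label{prop:lift}
There are even morphisms of complexes of degree zero
\[
\sigma\colon\cK_X\longrightarrow\cC_{\ge\{(0,0,0)\}},\qquad \tau\colon\cK_Y\longrightarrow\cC_{\ge I_0},
\]
where $I_0$ is a finite set of indices with $\beta_Y=0$. The part of $\sigma$ with $\beta_X=0$, and the part of $\tau$ with $\beta_Y=0$, are the isomorphisms of Propositions \ref{prop:X} and \ref{prop:Y}.
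\end{proposition}

\begin{proof}
We use Remark \ref{rmk:parameter}, with $B=X$ or $B=Y_g$. Consider the graph of the map sending an arc of $P_X$, \emph{resp.} an arc of $P_Y$ belonging to the sector $g$, to its centre in $B$. It is an algebraic chain with finitely many components. For $B=X$ its only component has index $(0,0,0)$, since $JU$ is dense in $JP_X$.

The associated factorizable chain consists of algebraic cycles, so its boundary vanishes. It therefore defines a morphism from $\Q_B$ to the complex of chains with parameter $B$. We take the direct image to $S$, using (C1) on each stratum, and push the chains forward along the proper maps $A_i\times_SB\to A_i$.

This gives compatible morphisms, in the derived category, to all the quotients of the target which involve finitely many indices. These quotients form a tower of bounded below complexes of injectives, with termwise split surjective maps. So the morphisms lift to a morphism of complexes into the limit. On the part $\beta_X=0$, \emph{resp.} $\beta_Y=0$, it is given by the fundamental cycle, as required.
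\end{proof}

\section{Comparison over a Novikov field}\label{sect:novikov}

\subsection{Coefficient rings}

Let $\omega_X$ be a combination of the elements of $\cD_X$ with positive, $\Q$-linearly independent real coefficients. Let $\Lambda_X$ be the field of series $\sum_{\beta\in N}c_\beta Q^\beta$ over $\Q$ having only finitely many terms with $\omega_X\cdot\beta$ below any given bound. It is complete for the valuation defined by $\omega_X$, and its valuation ring $\Lambda_X^\circ$ has residue field $\Q$. Define $\Lambda_Y$ from $\cD_Y$ in the same way.

Let $\mathcal R$ be the ring of series whose support lies in finitely many translates of $\Sigma_X$, and also in finitely many translates of $\Sigma_Y$. It is a subring of both $\Lambda_X$ and $\Lambda_Y$.

\begin{theorem}\label{thm:comparison}
There are even elements, with coefficients in $\Lambda_X$,
\[
\Psi\in\Ext^{\ge0}(\cK_X,\cK_Y),\quad \Xi\in\Ext^*(\cK_Y,\cK_X),\quad L_X\in\Ext^*(\cK_X,\cK_X),\quad L_Y\in\Ext^{\ge2}(\cK_Y,\cK_Y),
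\]
such that
\begin{enumerate}[$(i)$]
\item $\Psi\Xi=\mathrm{id}$ and $\Psi L_X=L_Y\Psi$;
\item $L_X$ has coefficients in $\Lambda_X^\circ$ and reduces to $c_1(H)$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Reduction to matrices}

Let $\cF$ be a bounded constructible complex on $S$, represented by a bounded complex of injectives. Apply $\Hom^\bullet(\cF,\Gd(-))$ to the system $(\cC_i,\partial_{i'i})$. We call an operator on such a system \emph{triangular} if it is homogeneous, commutes with $N$, and has components only for $i\le i'$.

The cohomology of the $i$-th term is $E_i=\Ext^*(\cF,\cC_i)$, which is finite-dimensional by (C1). Choose contractions of the terms onto the $E_i$, compatibly with $N$. The homological perturbation lemma gives a triangular differential on $(E_i)$, still denoted by $\partial$, and a triangular homotopy equivalence with the original system. Its formulas are finite sums in each component, because intervals in $I$ are finite. They restrict to the parts $\beta_X=0$ and $\beta_Y=0$.

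Choose homogeneous bases of the $E_i$ with $\beta_X=0$, and let $(b_r)$ be their union. The $Q^\beta b_r$ then give bases of all the $E_i$. Put
\[
|b_r|=\deg b_r+2K\cdot\beta_Y(b_r).
\]
By \eqref{eq:nef} and \eqref{eq:difference}, we have $|b_r|\ge\deg b_r$. The codimensions of the strata of $JP_X$ tend to infinity. Hence only finitely many $b_r$ have $\deg b_r$, or $|b_r|$, below a given bound.

Suppose that $Q^\beta b_{r'}$ occurs in the image of $b_r$ under a triangular operator of degree $d$, and put $\beta'=\beta+\beta_Y(b_{r'})-\beta_Y(b_r)$. Then
\begin{equation}\label{eq:support}
\beta\in\Sigma_X,\qquad\beta'\in\Sigma_Y,\qquad
\deg b_{r'}=\deg b_r+d+2K\cdot\beta,\qquad |b_{r'}|=|b_r|+d+2K\cdot\beta'.
\end{equation}
So the operator is a matrix over $\mathcal R$, and by \eqref{eq:nef} it raises $|\cdot|$ by at least $d$. It acts on both
\[
\Pi(\cF)=\prod_r\Lambda_Xb_r\qquad\text{and}\qquad \widehat E(\cF)=\Bigl\{\sum c_rb_r\in\Pi(\cF)\ :\ c_r\to0\Bigr\}.
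\]
Morphisms between complexes $\cF$, and homotopies between them, induce triangular operators. Hence $H(\widehat E(\cF))$ and $H(\Pi(\cF))$ are functors on the derived category, and the inclusion induces a natural map between them.

Composition with $\sigma$ or $\tau$ produces homogeneous cycles supported above finitely many indices. These cycles have coefficients in $\mathcal R$ and lie in $\widehat E(\cF)$. All their indices satisfy $\beta_Y\in\Sigma_Y$. Therefore
\begin{equation}\label{eq:filtered}
\sigma\text{ and }\tau\text{ send classes of degree }\alpha\text{ to cycles with }|\cdot|\ge\alpha.
\end{equation}

\subsection{The two completions}

\begin{lemma}\label{lem:A}
The map $\sigma\colon\Ext^*(\cF,\cK_X)\otimes\Lambda_X\to\widehat E(\cF)$ is a quasi-isomorphism. The same holds with coefficients in $\Lambda_X^\circ$.
\end{lemma}

\begin{proof}
The differential of the cone is $\partial_0+\partial_+$, where $\partial_0$ is the coefficient of $Q^0$. The entries of $\partial_+$ are supported in $\Sigma_X\setminus\{0\}$, so their valuations are bounded below by a positive constant. By Propositions \ref{prop:X} and \ref{prop:lift}, the differential $\partial_0$ is acyclic. Let $h$ be a contracting homotopy for it over $\Q$. Then $\partial h+h\partial=1+\partial_+h+h\partial_+$ is a null-homotopic chain map, and it is invertible by the geometric series. So the cone is acyclic.
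\end{proof}

\begin{lemma}\label{lem:B}
The map $\tau\colon\Ext^*(\cF,\cK_Y)\otimes\Lambda_X\to\Pi(\cF)$ is a quasi-isomorphism. A cycle with $|\cdot|\ge\alpha$ corresponds to an element of $\Ext^{\ge\alpha}(\cF,\cK_Y)\otimes\Lambda_X$.
\end{lemma}

\begin{proof}
Grade the cone by $|\cdot|$, placing $\Ext^\alpha$ in degree $\alpha-1$. Each graded piece is finite-dimensional. By \eqref{eq:support} and \eqref{eq:filtered}, the differential raises $|\cdot|$ by at least one. Let $\partial'$ be the part raising it by exactly one. This is a complex of finite matrices over $\mathcal R$.

We first extend its scalars to $\Lambda_Y$, and use the basis $Q^{-\beta_Y(b_r)}b_r$. The entries are now supported in $\Sigma_Y$. Their constant terms form an acyclic complex, by Propositions \ref{prop:Y} and \ref{prop:lift}. As in Lemma \ref{lem:A}, it follows that $\partial'$ is acyclic over $\Lambda_Y$.

Acyclicity is a condition on the ranks of the matrices. These ranks are determined by the vanishing of minors in $\mathcal R$. So $\partial'$ is also acyclic over $\Lambda_X$.

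The cone is complete for $|\cdot|$, whose values are discrete and bounded below. By successive approximation, each of its cycles with $|\cdot|\ge\alpha$ is the boundary of an element with $|\cdot|\ge\alpha-1$. This gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Apply Remark \ref{rmk:parameter} to $B=S\times\C$, with $T$ acting on $\C$ so that the associated line bundle on $X$ is $\mathcal O(H)$. Pull-back along the projection is a quasi-isomorphism on each stratum. So it has a triangular inverse once we pass to the $E_i$. Let $L$ be the push-forward along the zero section, followed by this inverse. It is an even triangular chain map of degree two, natural in $\cF$ on cohomology. On the part $\beta_X=0$ it induces $c_1(H)$.

By Lemmas \ref{lem:A} and \ref{lem:B}, the functors $H(\widehat E(-))$ and $H(\Pi(-))$ are represented by $\cK_X$ and $\cK_Y$, with coefficients in $\Lambda_X$. We now use the Yoneda lemma. The inclusion $\widehat E\subset\Pi$ defines $\Psi$. The map $\tau$, which takes values in $\widehat E$, defines $\Xi$. The operator $L$ defines $L_X$ and $L_Y$.

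Assertion $(i)$ is then clear, and $(ii)$ follows from the last sentence of Lemma \ref{lem:A}. The bounds on the degrees of $\Psi$ and $L_Y$ follow from \eqref{eq:filtered} and Lemma \ref{lem:B}, applied to the cycles $\sigma(\mathrm{id})$ and $L\tau(\mathrm{id})$.
\end{proof}

\section{Application: the McKay inequalities}\label{sect:application}

By itself, the surjection $\Psi$ only compares the sums of the Betti numbers up to a given degree. The next lemma uses the operators $L_X$ and $L_Y$ to separate the degrees.

\begin{lemma}\label{lem:linear}
Let $V=\bigoplus V^k$ and $W=\bigoplus W^\alpha$ be finite-dimensional vector spaces, graded by integers of a fixed parity and by rational numbers respectively. Let $\Psi\colon V\to W$ be a surjection with $\Psi(V^k)\subset W^{\ge k}$ for all $k$. Let $L_X$, $L_Y$ be endomorphisms with $\Psi L_X=L_Y\Psi$ and $L_Y(W^\alpha)\subset W^{\ge\alpha+2}$ for all $\alpha$.

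If $L_X$ induces an injection $V^{<k}\to V/V^{\ge k+2}$, then $\dim W^{[\alpha,\alpha+2)}\le\dim V^k$ for every real $\alpha\le k$.
\end{lemma}

\begin{proof}
Put $V_\alpha=\Psi^{-1}(W^{\ge\alpha})$. Then $V_\alpha\supset V^{\ge k}$, $V_{\alpha+2}\supset V^{\ge k+2}$ and $L_XV_\alpha\subset V_{\alpha+2}$. So $L_X$ embeds $V_\alpha\cap V^{<k}$ into $V_{\alpha+2}/V^{\ge k+2}$. Taking dimensions gives
\[
\dim V^{<k}-\dim W^{<\alpha}\ \le\ \dim V^{\le k}-\dim W^{<\alpha+2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a simple perverse sheaf $\mathcal S$ on $S$ and a parity. With $k$ and $d$ running over the integers of this parity, put
\[
V^k=\Hom(\mathcal S,{}^pH^kRf_*\Q)\otimes\Lambda_X,\qquad
W^\alpha=\bigoplus_{d+2a_g=\alpha}\Hom(\mathcal S,{}^pH^dRf_{g*}\Q)\otimes\Lambda_X .
\]
The elements of Theorem \ref{thm:comparison} are even, so they act on these spaces. They satisfy the assumptions in the first paragraph of Lemma \ref{lem:linear}.

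Let $k\le n$. The reduction of the map $V^{<k}\to V/V^{\ge k+2}$ induced by $L_X$ is $c_1(H)$. It is injective by the relative hard Lefschetz theorem, so the map itself is injective. By Lemma \ref{lem:linear},
\begin{equation}\label{eq:interval}
\dim W^J\le\dim V^k
\end{equation}
for every interval $J=[\alpha,\alpha+2)$ containing $k$. As $W$ has finitely many degrees, a small shift gives the same for every interval $J=(\alpha,\alpha+2]$ containing $k$.

The relative hard Lefschetz theorem also gives $\dim V^k=\dim V^{2n-k}$. Applied to the sectors, together with $a_g+a_{g^{-1}}=n-n_g$, it gives $\dim W^\alpha=\dim W^{2n-\alpha}$. Hence \eqref{eq:interval} holds for all $k$.

Take $J=[k-2\theta,k+2-2\theta)$. Then $d+2a_g\in J$ if and only if $k=d+2\lfloor a_g+\theta\rfloor$. So \eqref{eq:interval} is the inequality of multiplicities required in \S\ref{subsect:BBD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
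Apply Theorem \ref{thm:main} to $\cY=[\C^n/G]$ and $S=\C^n/G$. The sectors are the contractible spaces $(\C^n)^g/Z_G(g)$, and each has one point over the origin. Taking global cohomology, or the stalk at the origin, gives the result for $J=[k-\theta,k+1-\theta)$. The other half-open intervals follow by a small shift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
For $(i)$, apply Theorem \ref{thm:main} with $S=Y$ or with $S$ a point, and take cohomology.

One implication in $(ii)$ is Theorem \ref{thm:known}. Conversely, suppose that the total dimensions agree. Then $(i)$ is an equality for all $k$ and $\theta$. So $\sum_g\lfloor a_g+\theta\rfloor\dim H^*(Y_g)$ is independent of $\theta$, and all ages are integers. Thus $X$ and $\cY$ have the same Poincar\'e polynomial.

Let $Z$ be a common log resolution. By \cite{DL1,Ya}, the difference of these polynomials is the virtual Poincar\'e series of
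\[
\int_{JZ}\bigl(\mathbb L^{-\ord K_{Z/X}}-\mathbb L^{-\ord K_{Z/Y}}\bigr).
\]
We have $K_{Z/X}\le K_{Z/Y}$ by \S\ref{subsect:setup}. So this series has a positive leading coefficient unless $K_{Z/X}=K_{Z/Y}$.
\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}[$(i)$]
\item The bounds can be attained without crepancy. The terminal threefold singularity $\frac1r(1,-1,a)$ has $r-1$ twisted sectors, all of age in $(1,2)$. Corollary \ref{cor:local} gives $b_2\ge r-1$ and $b_4\ge r-1$, and both are equalities for the economic resolution.
\item The canonical hypothesis cannot be dropped. The surface singularity $\frac13(1,1)$ has ages $\frac23$ and $\frac43$, whereas its minimal resolution has $b_2=1$.
\item Let the binary icosahedral group act diagonally on the symplectic space $(\C^2)^d$. Its eight non-trivial conjugacy classes have age $d$. For $d=1$ they correspond to the eight exceptional curves of the $E_8$ singularity. For $d\ge2$ there is no crepant resolution, and yet every projective resolution has $b_{2d}\ge8$.
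\end{enumerate}
\end{remark}

\end{document}
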